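\documentclass[oneside,reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Subsonic flows past lifting airfoils]{Two Dimensional Subsonic Euler Flows with Large Vorticity Past Lifting Airfoils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
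We construct steady subsonic Euler flows past one or several airfoils of arbitrary shape, with the Kutta--Joukowski condition at every trailing edge. The incoming velocity profile is only required to be positive, bounded away from zero and infinity, and of bounded slope. The flows exist for all incoming densities above a critical value, and they lie on a connected branch along which the maximal Mach number takes every value below one. We obtain the sharp decay at infinity, zero drag, and a Kutta--Joukowski formula for the lift. The lift displaces the streamlines logarithmically. As a consequence, a flow which converges pointwise to a non-constant shear in the upstream has no lift, and the shear must instead be prescribed streamline by streamline. With this formulation the flow is unique if the shear is weak on the streamlines that pass near the airfoils, however strong it is on the others.
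\end{abstract}

\maketitle

\section{Introduction and Main Results}

The theory of lift rests on the plane flow past an airfoil with a sharp trailing edge, where the Kutta--Joukowski condition selects the circulation. For irrotational subsonic flows this problem was solved in the 1950s. After the work of Shiffman \cite{Shiffman}, Bers \cite{Bers} proved that the flow exists up to a critical free stream Mach number, at which it approaches the sonic state. Finn and Gilbarg \cite{FG} obtained uniqueness, the expansion at infinity, and the formulas for lift and drag. For bodies with more than one protruding corner there are obstructions to existence, see Elling \cite{Elling}.

An airfoil in a wake or a jet meets a sheared stream. The flow then has vorticity, and the Euler system is of mixed hyperbolic-elliptic type. The aerodynamic literature treats this case by explicit solutions with constant vorticity \cite{Tsien} and by thin airfoil theory \cite{TL}. A rigorous theory was developed for nozzles by Xie and Xin \cite{XX}, and was extended to large vorticity in \cite{DXX,CHWX}. After a perturbative result of J. Chen \cite{CJ} in a half plane, Chen, Du, Xie and Xin \cite{CDXX} constructed flows past a wall for convex or nearly constant incoming profiles, and flows past a symmetric body for nearly constant even profiles. Wang, Wang and Wang \cite{WWW} recently treated axisymmetric bodies. By symmetry, these bodies have no lift. The results known to us for rotational flows past non-symmetric airfoils concern thin profiles with an attached vortex sheet. They are due to Chen, Xin and Zang \cite{CXZ} in a half plane, to J. Chen \cite{CJ2} in the plane, and to Chen, You and Zang \cite{CYZ} in a nozzle. The aim of this paper is a theory of lifting flows, in the spirit of \cite{Bers,FG}, which allows arbitrary airfoils and arbitrarily large vorticity.

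We consider the steady isentropic Euler system
\begin{equation}\label{euler}
\left\{\begin{aligned}
&(\rho u)_{x_1}+(\rho v)_{x_2}=0,\\
&(\rho u^2+p)_{x_1}+(\rho uv)_{x_2}=0,\\
&(\rho uv)_{x_1}+(\rho v^2+p)_{x_2}=0,
\end{aligned}\right.
\end{equation}
with $p=\rho^\gamma$ and $\gamma>1$. The speed, the sound speed, the Mach number, the enthalpy and the Bernoulli function are
\[
q=\sqrt{u^2+v^2},\quad c(\rho)=\sqrt{\gamma\rho^{\gamma-1}},\quad M=\frac qc,\quad h(\rho)=\frac{\gamma\rho^{\gamma-1}}{\gamma-1},\quad B=\frac{q^2}2+h(\rho).
\]

The airfoils $K_1,\dots,K_N$, $N\ge1$, are disjoint closed Jordan domains. Each boundary $\Gamma_j=\p K_j$ is a regular $C^3$ arc whose two ends meet at the trailing edge $T_j$. There $K_j$ has an interior angle $\alpha_j\in[0,\pi)$, so cusps are allowed. We put $\Om=\R^2\setminus\bigcup K_j$ and $\Gamma=\bigcup\Gamma_j$. The slip condition and the Kutta--Joukowski condition are
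\begin{equation}\label{slip}
(u,v)\cdot\vec n=0\ \text{ on }\Gamma\setminus\{T_1,\dots,T_N\},\qquad (\rho,u,v)\in C^1(\Om)\cap C(\Ob),\quad\rho>0.
\end{equation}
With $\Gamma$ oriented counterclockwise, the total drag and lift are $D=-\oint_\Gamma p\,dx_2$ and $L=\oint_\Gamma p\,dx_1$.

The incoming stream has a constant density $\rho_0$ and a velocity profile $U$ such that
\begin{equation}\label{H}
U\in C^2(\R),\qquad 0<\underline u\le U\le\bar u,\qquad |U'|\le\bar\omega
\end{equation}
for some constants $\underline u$, $\bar u$, $\bar\omega$. In \cite{CDXX} the stream is prescribed by
\begin{equation}\label{old}
(\rho,u,v)(x_1,x_2)\to(\rho_0,u_0(x_2),0)\quad\text{as }x_1\to-\infty,\ \text{ for every }x_2 .
\end{equation}
Theorem \ref{th3} below shows that this condition is incompatible with lift. We therefore prescribe the velocity on each streamline instead of each horizontal line. Define the stream function $\psi$ and the \emph{label} $Y$ by
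\begin{equation}\label{label}
\rho_0\nabla\psi=(-\rho v,\rho u),\qquad\psi=0\ \text{ on }\Gamma_1,\qquad\psi(x)=\int_0^{Y(x)}U(y)\,dy .
\end{equation}
Thus $Y(x)$ is the height which the streamline through $x$ has in the undisturbed shear flow. We require
\begin{gather}
B=\tfrac12U(Y)^2+h(\rho_0)\quad\text{in }\Om,\label{bern}\\
(\rho,\ u-U(Y),\ v)\to(\rho_0,0,0)\quad\text{as }|x|\to\infty.\label{far}
\end{gather}
The first airfoil lies on the streamline with label $0$, and a translation of $U$ places it on any other one. The labels of the other airfoils and all circulations are unknown. A solution of \eqref{euler}, \eqref{slip}, \eqref{bern} and \eqref{far} with $\M:=\sup_\Om M<1$ is called a \emph{Kutta flow} with data $(\rho_0,U)$.

Our main result is the following.

\begin{theorem}\label{th1}
For any airfoils $K_1,\dots,K_N$ and any $U$ satisfying \eqref{H}, there is a critical value $\rho_{cr}>0$ such that a Kutta flow with data $(\rho_0,U)$ exists for every $\rho_0>\rho_{cr}$. Moreover,
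\begin{enumerate}
\item for each $m\in(0,1)$ there is $\rho_m$, depending on $U$ only through the constants in \eqref{H}, such that a Kutta flow with $\M\le m$ exists for every $\rho_0\ge\rho_m$;
\item the flows continue up to the sonic state: there is a connected set $\C$ of Kutta flows, in which incompressible flows $(\rho_0=\infty,\ \M=0)$ are admitted, such that $\M$ takes every value of $[0,1)$ on $\C$, and $\rho_{cr}=\inf_\C\rho_0$.
\end{enumerate}
\end{theorem}

Connectedness refers to the distance $|\e-\tilde\e|+\sup_\Om|\nabla Y-\nabla\tilde Y|$, where $\e=c(\rho_0)^{-2}$. The next theorem describes the far field and the forces.

\begin{theorem}\label{th2}
Every Kutta flow has the following properties.
\begin{enumerate}
\item $|\rho-\rho_0|+|u-U(Y)|+|v|\le C/|x|$ for large $|x|$.
\item The drag vanishes, and
\begin{equation}\label{KJ}
L=-\rho_0\lim_{r\to\infty}\oint_{|x|=r}U(Y)\big\{(u-U(Y))\,dx_1+v\,dx_2\big\}.
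\end{equation}
\item If $L=0$, then $Y-x_2$ has a finite limit at infinity. If $L\neq0$, then $(Y-x_2)/(L\log|x|)$ lies between two positive constants for large $|x|$. If $U(y)\to U_\pm$ as $y\to\pm\infty$ and $M_\pm=U_\pm/c(\rho_0)$, then
\begin{equation}\label{loglaw}
\lim_{|x|\to\infty}\frac{Y-x_2}{\log|x|}=\frac{L}{\pi\rho_0}\bigg(\frac{U_+^2}{\sqrt{1-M_+^2}}+\frac{U_-^2}{\sqrt{1-M_-^2}}\bigg)^{-1}.
\end{equation}
\end{enumerate}
\end{theorem}

So a lifting airfoil moves any given shear layer infinitely far from the axis. This leads to a version of d'Alembert's paradox for the lift, in which \eqref{bern} is not assumed.

\begin{theorem}\label{th3}
Let $(\rho,u,v)$ satisfy \eqref{euler}, \eqref{slip} and $\M<1$, and let $B-h(\rho_0)$ lie between two positive constants outside a bounded set. If \eqref{old} holds with a positive non-constant function $u_0$, then $L=D=0$.
\end{theorem}

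For uniqueness we restrict the shear on a bounded range of labels only.

\begin{theorem}\label{th4}
Given the airfoils, $\gamma$, the constants in \eqref{H} and $m\in(0,1)$, there is $\delta>0$ with the following property. If $U$ satisfies \eqref{H} and
\begin{equation}\label{weak}
|U'(y)|+|U''(y)|\le\delta\quad\text{for }|y|\le1/\delta,
\end{equation}
then for each $\rho_0$ there is at most one Kutta flow with $\M\le m$.
\end{theorem}

By scaling, Theorem \ref{th4} applies to every fixed $U$ once the configuration of airfoils is shrunk sufficiently. The corollary below shows that the change from \eqref{old} to \eqref{far} cannot be avoided.

\begin{corollary}\label{cor}
Let $N=1$. Suppose that the classical incompressible irrotational Kutta flow past $K_1$ has non-zero lift, as it does for all but two angles of attack. Then $\delta$ in Theorem \ref{th4} can be chosen so that the following holds for $\rho_0\ge1/\delta$.
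\begin{enumerate}
\item Under \eqref{H} and \eqref{weak} there is exactly one Kutta flow with $\M\le m$, and its lift is not zero.
\item If $u_0$ is non-constant, satisfies \eqref{H}, and $|u_0'|+|u_0''|\le\delta$ on $\R$, then there is no flow as in Theorem \ref{th3} with $\M\le m$ for which $B$ is a function of $\psi$ throughout $\Om$.
\end{enumerate}
\end{corollary}

We add some remarks on the scope of these results.

\begin{remark}
For constant $U$ and $N=1$ we are in the setting of \cite{Bers,FG}, and \eqref{KJ} is the Kutta--Joukowski formula. In general $U$ need not be convex, even, or close to a constant, and it need not have limits at infinity. Periodic profiles are allowed, for example.
\end{remark}

\begin{remark}
In \cite{CDXX} the critical density is described by an alternative, and the flows are not shown to approach the sonic state. Theorem \ref{th1} gives, for every $m\in(0,1)$, a flow whose maximal Mach number equals $m$. We do not claim that $\C$ is a graph over $\rho_0$, or that there are no flows for $\rho_0<\rho_{cr}$. Uniqueness without \eqref{weak} is also left open.
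\end{remark}

\begin{remark}
Shear can produce eddies near a body, see \cite{Fraenkel}, and we do not exclude them. By \eqref{far} they are confined to a bounded region. In an eddy, \eqref{bern} assigns the same Bernoulli function as on the unbounded streamline with the same label. The flows are classical solutions of \eqref{euler} in all of $\Om$ in any case.
\end{remark}

Let us describe the proof. We start from the stream function formulation of \cite{XX,CDXX}. The uniform estimates of \cite{CDXX} show that $\psi$ differs from the stream function of the shear flow by a bounded function with square integrable gradient. By Theorem \ref{th2} such estimates are false for lifting flows. We work with the pressure and the flow angle instead. It is classical that they satisfy a homogeneous first order elliptic system away from stagnation points. The key observation is that the pressure at a stagnation point exceeds the incoming pressure by a definite amount. The system can therefore be used on a sublevel set of the pressure, with no knowledge of the streamline topology. It yields a bounded Dirichlet integral, then a circle on which pressure and angle are almost constant, and then, by Stokes' theorem, the same outside that circle. The size of the vorticity does not enter this step.

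The Kutta--Joukowski condition is expressed as $H^2$ regularity at the trailing edges. By Hopf's lemma, a function with this regularity cannot take an extremum on an airfoil. This fact makes the linear problem invertible. It also gives the a priori bound for the speed and the uniqueness. The use of quasiconformal mappings for subsonic flows goes back to \cite{Bers,FG}, and our $H^2$ estimate is a form of the classical identity of Bernstein, as used for polygons in \cite{Grisvard}.

The paper is arranged as follows. Section \ref{s2} reduces the problem to an equation for $Y$. Section \ref{s3} contains the uniform estimates and the existence proof. Theorems \ref{th2} and \ref{th3} are proved in Section \ref{s4}, and Theorem \ref{th4} and Corollary \ref{cor} in Section \ref{s5}. Section \ref{s6} completes the proof of Theorem \ref{th1}. The linear theory is given in Appendix \ref{app}, which is independent of the other sections.

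\section{Reformulation of the Problem}\label{s2}

\subsection{The equation for the label}
Put
\[
\vr=\frac\rho{\rho_0},\qquad\e=\frac1{c(\rho_0)^2},\qquad P=\frac{p-\rho_0^\gamma}{\rho_0},\qquad w=Y-x_2 ,
\]
and let $e_1,e_2$ be the coordinate vectors. Then
\begin{equation}\label{vel}
\vr\,(-v,u)=\nabla\psi=U(Y)\nabla Y .
\end{equation}
With $s=\e U(Y)^2$ and $\xi=\nabla Y$, the Bernoulli law \eqref{bern} and the Mach number become
\begin{equation}\label{rho}
\frac{\vr^{\gamma-1}-1}{\gamma-1}=\frac s2\Big(1-\frac{|\xi|^2}{\vr^2}\Big),\qquad M^2=\frac{s|\xi|^2}{\vr^{\gamma+1}} .
\end{equation}
The root with $M<1$ is a smooth function $\vr(s,\xi)$ on a relatively open subset of $[0,1)\times\R^2$, and $\vr(s,\xi)=1$ for $|\xi|=1$. Since $M$ increases with $|\xi|$, the set $\{\xi:M\le m\}$ is convex, and it contains the unit disc if $s\le m^2$. The identity $\vr^{\gamma-1}(1+\frac{\gamma-1}2M^2)=1+\frac{\gamma-1}2s$ shows that $\vr$ lies between two positive constants depending only on $\gamma$. Furthermore,
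\begin{equation}\label{P}
P=\tfrac12\Pi(\vr)\big(U(Y)^2-q^2\big),\qquad\Pi(\vr)=\frac{(\gamma-1)(\vr^\gamma-1)}{\gamma(\vr^{\gamma-1}-1)},
\end{equation}
where $\Pi$ is smooth and positive, and $\Pi(1)=1$. We admit the value $\e=0$. Then $\vr=1$, $M=0$, and \eqref{P} defines the pressure of an incompressible flow. In all cases $P\le0$ if and only if $|\nabla Y|\ge1$.

For a $C^1$ function $Y$ such that $\vr(s,\nabla Y)$ is defined everywhere, set
\[
\M(\e,Y)=\max\big\{\sqrt\e\,\sup U,\ \sup M\big\}.
\]
If $\nabla Y\to e_2$ at infinity, then $Y$ takes all real values on distant vertical lines, so $\M(\e,Y)=\sup M$.

\begin{prop}\label{p21}
Kutta flows correspond, by \eqref{vel} and \eqref{rho}, to the functions $Y\in C^2(\Om)\cap C^1(\Ob)$ with $\M(\e,Y)<1$ which satisfy
\begin{equation}\label{eqY}
\Div\Big(\frac{U(Y)\nabla Y}{\vr}\Big)=\vr\,U'(Y),\qquad Y=0\ \text{on }\Gamma_1,\qquad Y\ \text{is constant on each }\Gamma_j,
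\end{equation}
and $\nabla Y\to e_2$ as $|x|\to\infty$.
\end{prop}

\begin{proof}
The continuity equation and the slip condition say that $\psi$ exists and is constant on each $\Gamma_j$. The momentum equations are then equivalent to $\nabla B+\omega\nabla\psi/\vr=0$, where $\omega=v_{x_1}-u_{x_2}=-\Div(\nabla\psi/\vr)$. By \eqref{bern}, $\nabla B=U'(Y)\nabla\psi$. Hence \eqref{eqY} implies \eqref{euler}, and \eqref{euler} implies the differential equation on the closure of $\{\nabla\psi\ne0\}$. On a component of the remaining open set, $\omega=0$ and $Y$ is constant. Continuity at its boundary gives $U'(Y)=0$, so the equation holds there too. The conditions at infinity are equivalent by \eqref{vel} and \eqref{rho}.
\end{proof}

Differentiating \eqref{rho}, one writes the equation in \eqref{eqY} in either of the forms
\begin{equation}\label{nondiv}
a_{ij}\p_{ij}\psi=\vr^2U'(Y),\qquad a_{ij}\p_{ij}Y=\frac{U'(Y)}{U(Y)}\big(\vr^2-|\nabla Y|^2\big),
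\end{equation}
where
\[
a_{ij}=(1-M^2)\delta_{ij}+\frac{\e\,\p_i\psi\,\p_j\psi}{\vr^{\gamma+1}} .
\]
The eigenvalues of $(a_{ij})$ are $1-M^2$ and $1$. The right-hand side of the second equation in \eqref{nondiv} vanishes for $\nabla Y=e_2$. Therefore
\begin{equation}\label{eqw}
a_{ij}\p_{ij}w+b\cdot\nabla w=0,\qquad b=-\frac{U'(Y)}{U(Y)}\int_0^1\nabla_\xi\big(\vr(s,\xi)^2-|\xi|^2\big)\Big|_{\xi=e_2+t\nabla w}\,dt .
\end{equation}
In particular, $w$ obeys the maximum principle. By the $W^{2,p}$ and Schauder theory \cite{GT}, a solution is of class $C^{2,\beta}$ up to the boundary away from the trailing edges. By Lemma \ref{A1}(c), it belongs to $H^2$ near them.

\subsection{The pressure and the flow angle}
Where $q>0$, write $(u,v)=q(\cos\theta,\sin\theta)$ with $\theta\in\R/2\pi\mathbb Z$. Let $\p_\tau$ and $\p_n$ be the derivatives in the directions $\tau=(\cos\theta,\sin\theta)$ and $n=(-\sin\theta,\cos\theta)$. For any $C^1$ Euler flow,
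\[
\vr q^2\p_\tau\theta+\p_nP=0,\qquad\vr q\,\p_\tau q+\p_\tau P=0,\qquad\p_\tau(\vr q)+\vr q\,\p_n\theta=0 .
\]
Since $q^2\p_\tau\vr=M^2\p_\tau P$, it follows that
\begin{equation}\label{CR}
\vr q^2\p_\tau\theta=-\p_nP,\qquad\vr q^2\p_n\theta=(1-M^2)\p_\tau P .
\end{equation}
Equivalently, for every Lipschitz function $g$,
\begin{equation}\label{wedge}
dg\wedge d\theta=A\nabla P\cdot\nabla g\,dx,\qquad A=\frac{(1-M^2)\,\tau\otimes\tau+n\otimes n}{\vr q^2}.
\end{equation}
Where $M\le m<1$ and $q$ lies between two positive constants, $A$ is uniformly elliptic and $|\nabla\theta|\le C|\nabla P|$. There the map $\Phi=P+i\theta$ is quasiregular, that is, $|\nabla\Phi|^2\le C\det\nabla\Phi$.

By \eqref{P} there is a constant $P_*>0$, depending only on $\gamma$ and $\underline u$, such that
\begin{equation}\label{Pstar}
q\ge\underline u/2\quad\text{wherever}\quad P\le2P_* .
\end{equation}

\section{Existence of subsonic solutions}\label{s3}

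In this section $m\in(0,1)$ is fixed. Constants are called \emph{uniform} if they depend only on $m$, $\gamma$, the airfoils and the constants in \eqref{H}.

Let $B_r=\{|x|<r\}$, and choose $R_0$ such that the airfoils lie in $B_{R_0/2}$. For $R>2R_0$ we approximate $\Om$ by the periodic channel
\[
\Om_R=\big((\R/2R\mathbb Z)\times(-R,R)\big)\setminus\textstyle\bigcup K_j .
\]
A \emph{solution in $\Om_R$} is a function $Y\in C^1(\Ob_R)\cap H^2(\Om_R)$ which satisfies \eqref{eqY} and the condition
\begin{equation}\label{wall}
w\ \text{takes one and the same unknown constant value on both walls }x_2=\pm R .
\end{equation}
We put $\Om_\infty=\Om$, and a solution in $\Om_\infty$ is a function as in Proposition \ref{p21}. A solution in $\Om_R$, $R\le\infty$, is called \emph{admissible} if $\M(\e,Y)\le m$ and
\begin{equation}\label{E}
w\ \text{attains its minimum or its maximum over }\Ob_R\text{ on }\Gamma .
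\end{equation}
For finite $R$, property \eqref{E} follows from \eqref{eqw} and \eqref{wall}. For $R=\infty$ it will be verified in Section \ref{s4}.

We often use the logarithmic cut-off functions $\zeta_n$. They have compact support, equal $1$ on $B_n$, and satisfy $0\le\zeta_n\le1$ and $\|\nabla\zeta_n\|_{L^2}\to0$.

\subsection{Uniform estimates}
On the walls $\theta\in\{0,\pi\}$ wherever $q>0$, so $d\theta$ vanishes along them. By \eqref{wedge} and Stokes' theorem, $\int A\nabla P\cdot\nabla g\,dx=0$ for every Lipschitz function $g$ with compact support in $(\Ob_R\setminus\Gamma)\cap\{q>0\}$. Let $l\le2P_*$, and let $g=(l-P)_+$, or the restriction of this function to some of the components of $\{P<l\}$. Testing with $\zeta^2g$ and using \eqref{Pstar}, we get
\begin{equation}\label{cacc}
\int\zeta^2|\nabla g|^2\,dx\le C\int g^2|\nabla\zeta|^2\,dx,
\end{equation}
provided that $\zeta g$ has compact support disjoint from $\Gamma$. Here $C$ depends on $m$, $\gamma$, $\underline u$ and $\sup q$.

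\begin{lemma}\label{l31}
For a solution in $\Om_R$, $R\le\infty$, with $\M\le m$, and for $l\le2P_*$, every component of $\{x\in\Ob_R:P<l\}$ meets $\Gamma$.
\end{lemma}

\begin{proof}
Let $G$ be a component which does not meet $\Gamma$. Choose $l'<l$ such that $g=(l'-P)_+\mathbf 1_G$ is not identically zero. Then $g$ is bounded and vanishes near $\Gamma$. Apply \eqref{cacc} with $\zeta=1$ if $R<\infty$, and with $\zeta=\zeta_n$, $n\to\infty$, if $R=\infty$. It shows that $g$ is constant, hence zero. This is a contradiction.
\end{proof}

\begin{prop}\label{p32}
There are uniform constants $R_*$ and $\Lambda$ such that $|\nabla Y|\le\Lambda$ for every admissible solution in $\Om_R$ with $R_*\le R\le\infty$.
\end{prop}

\begin{proof}
Otherwise there are profiles $U_n$ satisfying \eqref{H}, and admissible solutions $(\e_n,Y_n)$ in $\Om_{R_n}$, $n\le R_n\le\infty$, such that $\Lambda_n=\sup|\nabla Y_n|\to\infty$. By \eqref{rho}, $\e_n\Lambda_n^2$ is bounded, so $\e_n\to0$. Put $\vp_n=\psi_n/\Lambda_n$. Then $|\nabla\vp_n|\le\bar u$ and $\vp_n=0$ on $\Gamma_1$. By \eqref{nondiv},
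\[
|a^{(n)}_{ij}\p_{ij}\vp_n|\le C/\Lambda_n .
\]
By Lemma \ref{A1}, a subsequence converges in $C^1_{loc}(\Ob)$ and weakly in $H^2_{loc}(\Ob)$ to a function $\vp$ which is constant on each $\Gamma_j$. We may assume that $\e_n\Lambda_n^2$ converges. The coefficients $a^{(n)}_{ij}$ are continuous functions of $\e_nU_n(Y_n)^2$, which tends to zero uniformly, and of $\sqrt{\e_n}\Lambda_n\nabla\vp_n$. So they converge locally uniformly, and $\vp$ solves a uniformly elliptic equation $a_{ij}\p_{ij}\vp=0$.

By \eqref{P}, $\inf P_n\le-c\Lambda_n^2$ for large $n$. By Lemma \ref{l31} this infimum is attained on $\Gamma$. Using \eqref{P} again, we find $\max_\Gamma|\nabla\vp_n|\ge c>0$. Hence $\vp$ is not constant.

By \eqref{E}, we may assume that every $w_n$ attains its minimum on $\Gamma$, the other case being symmetric. Then $Y_n(x)\ge\min_\Gamma Y_n-R_0-|x_2|$, and so
\[
\vp_n(x)\ge\min_\Gamma\vp_n-\bar u\,(R_0+|x_2|)/\Lambda_n .
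\]
Thus $\vp$ attains its minimum on $\Gamma$. This contradicts Lemma \ref{A2}.
\end{proof}

The next lemma is the main estimate. It uses the Bernoulli law only through \eqref{Pstar}.

\begin{lemma}\label{l33}
Consider a $C^1$ Euler flow in $\Ob_R\setminus B_{R_0/2}$, $R\le\infty$, which is tangent to the walls. Suppose that $M\le m$, that $|P|+q+\vr+\vr^{-1}\le Q$, and that \eqref{Pstar} holds. Suppose also that every circle $\p B_r$ with $R_0<r<R$ meets $\{P<P_*\}$. Then for each $\eta\in(0,\min\{1,P_*/2\})$ there is $r_\eta$, depending only on $\eta,m,Q,\underline u,P_*,R_0$, with the following property. If $R>r_\eta$, there are constants $P_1<P_*$ and $\theta_1$ such that
\[
|P-P_1|\le\eta,\qquad|\theta-\theta_1|\le\eta\qquad\text{in }\Ob_R\setminus B_{r_\eta}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. A good circle.} Apply \eqref{cacc} to $g=(2P_*-P)_+$, with a function $\zeta$ which vanishes near $\overline{B_{R_0/2}}$ and equals $1$ outside $B_{R_0}$. If $R=\infty$, multiply $\zeta$ by $\zeta_n$ and let $n\to\infty$. This gives
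\begin{equation}\label{energy}
\int_{\{P<2P_*\}\setminus B_{R_0}}\big(|\nabla P|^2+|\nabla\theta|^2\big)\,dx\le C .
\end{equation}
Let $\ell(r)$ be the integral of $|\nabla P|+|\nabla\theta|$ over $\p B_r\cap\{P<2P_*\}$. By the Cauchy--Schwarz inequality, $\int_{R_0}^{R}\ell(r)^2\,dr/r\le C'$. Choose $r_\eta$ with $\log(r_\eta/R_0)>C'/\eta^2$. Then, as in the Courant--Lebesgue lemma, $\ell(r)\le\eta$ for some $r\in(R_0,r_\eta)$.

Let $(P_1,\theta_1)$ be the value of $(P,\theta)$ at a point of $\p B_r$ where $P<P_*$. As we go around the circle from this point, $P$ cannot reach $2P_*$. Hence
\begin{equation}\label{circle}
|P-P_1|\le\eta\ \text{ and }\ |\theta-\theta_1|\le\eta\ \text{ on }\p B_r,\qquad\oint_{\p B_r}d\theta=0 .
\end{equation}

\emph{Step 2. The exterior of the circle.} Let $O=\Om_R\setminus\overline{B_r}$, which is connected. Let $g$ be a bounded locally Lipschitz function supported in $\{P\le2P_*\}$, with $\nabla g\in L^2(O)$. Then
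\begin{equation}\label{stokes}
\int_Odg\wedge d\theta=-\oint_{\p B_r}g\,d\theta .
\end{equation}
Indeed, the walls do not contribute. If $R=\infty$, we insert $\zeta_n$, and the error tends to zero by \eqref{energy}.

First take $g=F(P)$. Here $F$ is Lipschitz, $F=0$ on $[2P_*,\infty)$, $F'=0$ on $[P_1-\eta,P_1+\eta]$, and $F'=1$ on the rest of $(-\infty,2P_*)$. The right-hand side of \eqref{stokes} vanishes by \eqref{circle}. The left-hand side equals $\int_OF'(P)A\nabla P\cdot\nabla P\,dx$. So $F(P)$ is constant in $O$, which means that $|P-P_1|\le\eta$ in $O$. In particular $P<2P_*$, and $\theta$ is defined in all of $O$.

Next take $g=P\,G(\theta)$, where $G\ge0$ is smooth and vanishes exactly on the arc $|\theta-\theta_1|\le\eta$. Now \eqref{stokes} reads $\int_OG(\theta)A\nabla P\cdot\nabla P\,dx=0$. By \eqref{CR}, $\nabla\theta=0$ where $G(\theta)>0$. So $G(\theta)$ is constant in $O$, and it vanishes on $\p B_r$.
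\end{proof}

\begin{prop}\label{p34}
For each $\delta>0$ there is $r(\delta)$, depending only on $\delta$ and uniform constants, such that every admissible solution in $\Om_R$, $r(\delta)<R\le\infty$, satisfies
\[
|\nabla Y-e_2|\le\delta\quad\text{in }\Ob_R\setminus B_{r(\delta)} .
\]
\end{prop}

\begin{proof}
Let $R<\infty$. By \eqref{wall}, $Y$ increases by $2R$ along the segment $x_1=R$. Hence there is a point $x^*$ on it with $\p_2Y(x^*)=1$, and then $P(x^*)\le0$. By Lemma \ref{l31}, the component of $\{P<P_*\}$ containing $x^*$ meets $\Gamma$. So it meets every circle $\p B_r$ with $R_0<r<R$. If $R=\infty$, the same is true of the component which contains a neighbourhood of infinity. In view of Proposition \ref{p32}, Lemma \ref{l33} applies with a uniform $Q$.

Let $\eta$ be small. If $R=\infty$, then $|P_1|,|\theta_1|\le\eta$, since $(P,\theta)\to(0,0)$. If $R<\infty$, then $\theta\in\{0,\pi\}$ on the walls and $\cos\theta(x^*)>0$, so $|\theta_1|\le\eta$. Consequently $|\nabla Y(x^*)|=1/\cos\theta(x^*)=1+O(\eta^2)$, and $|P(x^*)|\le C\eta^2$. In both cases $|P|+|\theta|\le C\eta$ outside $B_{r_\eta}$. Since $\nabla Y=(\vr q/U)(-\sin\theta,\cos\theta)$, the assertion follows.
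\end{proof}

\subsection{Solutions in channels}
A continuum is a compact connected set. We use the Leray--Schauder continuation theorem in the following form \cite{Mawhin}. Let $E$ be a Banach space, let $\mathcal O$ be a bounded relatively open subset of $[0,\infty)\times E$, and let $\mathcal T:\overline{\mathcal O}\to E$ be compact and continuous. Suppose that the degree of $I-\mathcal T(0,\cdot)$ on the slice $\mathcal O_0$ is defined and not zero. Then a continuum of solutions of $Y=\mathcal T(\lambda,Y)$ joins this slice to the relative boundary of $\mathcal O$.

\begin{prop}\label{p35}
For $R_*\le R<\infty$ there is a continuum, in $\R\times C^1(\Ob_R)$, of admissible solutions $(\e,Y)$ in $\Om_R$ which contains a point with $\e=0$ and a point with $\M=m$.
\end{prop}

\begin{proof}
Let $\beta$ be the exponent of Lemma \ref{A1}(b) for $\sigma=1/2$, and put $E=C^{1,\beta/2}(\Ob_R)$. For $\lambda\ge0$ we use the data $\e=\lambda$ and $U$. For $-1\le\lambda<0$ we use $\e=0$ and the profile $(1+\lambda)U-\lambda\underline u$, which satisfies \eqref{H} with the same constants. By Proposition \ref{p32}, \eqref{nondiv} and Lemma \ref{A1}, there is $\Lambda'$ such that $\|Y\|_E<\Lambda'$ for all corresponding admissible solutions. The set
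\[
\mathcal O=\{(\lambda,Y)\in[-1,\infty)\times E:\ \M<m,\ \|Y\|_E<\Lambda'\}
\]
is bounded and relatively open, and $\M\le m$ on its closure.

For $(\lambda,Y)\in\overline{\mathcal O}$, compute $a_{ij}$ and $b$ from $Y$ as in \eqref{eqw}, and put $\mathcal L=a_{ij}\p_{ij}+b\cdot\nabla$. Fix a smooth function $Y_0$ which vanishes near $\Gamma$ and equals $x_2$ near the walls. By Lemma \ref{A3} there is a unique $\vp$ in the space $X$ defined there such that $\mathcal L\vp=-\mathcal L(Y_0-x_2)$. Set $\mathcal T(\lambda,Y)=Y_0+\vp$. The fixed points of $\mathcal T$ are exactly the solutions in $\Om_R$ which belong to $\overline{\mathcal O}$.

The coefficients depend continuously on $(\lambda,Y)$ and range over a relatively compact subset of $C(\Ob_R)$. Lemma \ref{A3} applies to every operator in the closure of this family. Hence the inverses $\mathcal L^{-1}:L^2\to X$ are bounded on $\overline{\mathcal O}$ and depend continuously on $(\lambda,Y)$. So $\vp$ is bounded in $H^2$ and $b\cdot\nabla\vp$ is bounded in $L^4$. By Lemma \ref{A1}(b), $\vp$ is bounded in $C^{1,\beta}$. Thus $\mathcal T$ is compact and continuous.

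For $\lambda\le0$ the slice $\mathcal O_\lambda$ is the ball $\|Y\|_E<\Lambda'$, and there is no fixed point on its boundary. At $\lambda=-1$ we have $\mathcal L=\Delta$, so $\mathcal T(-1,\cdot)$ is constant. Its value is an admissible solution and therefore lies in the ball. Hence the degree equals $1$ at $\lambda=-1$, and also at $\lambda=0$. The continuation theorem gives a continuum in $\{\lambda\ge0\}$ which reaches $\p\mathcal O$. By the choice of $\Lambda'$, it can do so only where $\M=m$.
\end{proof}

\subsection{Solutions in the exterior domain}
Let $\mathcal S^m$ be the set of solutions $(\e,Y)$ in $\Om$ with $\M\le m$. We recall that the continua contained in a compact metric space form a compact set for the Hausdorff distance \cite{Nadler}.

\begin{prop}\label{p36}
There is a continuum $\C^m\subset\mathcal S^m$, in $\R\times C^1_{loc}(\Ob)$, which contains a point with $\e=0$ and a point with $\M=m$.
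\end{prop}

\begin{proof}
Take $R_n\to\infty$ and the continua of Proposition \ref{p35}. Multiply their elements by a cut-off function which equals $1$ on $B_{R_n/2}$ and is supported in $B_{R_n}$. By Proposition \ref{p32} and Lemma \ref{A1}, the resulting continua lie in one compact subset of $\R\times C^1_{loc}(\Ob)$. A subsequence converges in the Hausdorff distance to a continuum $\C^m$.

Each $(\e,Y)\in\C^m$ is a limit of admissible solutions $(\e_n,Y_n)$ in $\Om_{R_n}$, so it satisfies \eqref{eqY}. By Proposition \ref{p34}, $\nabla Y\to e_2$ at infinity. The same proposition gives $M_n\le\sqrt{\e_n}\sup U+C\delta$ outside $B_{r(\delta)}$, while $M_n\to M$ uniformly inside this disc. Hence $\M(\e_n,Y_n)\to\M(\e,Y)$, and the assertions follow.
\end{proof}

On $\C^m$ we have $|\nabla Y|\le\Lambda$, so $\M^2\le C\e$ with a uniform $C$. By connectedness, $\e$ takes every value of $[0,m^2/C]$ on $\C^m$. This proves Theorem \ref{th1}(1).

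\section{Asymptotic behavior, lift and drag}\label{s4}

In Subsections \ref{s41} and \ref{s42} we consider a flow which satisfies \eqref{euler}, \eqref{slip}, \eqref{far} and $\M\le m<1$, or its counterpart with $\e=0$. We need \eqref{bern} only outside a disc, and we need $U$ only to be continuous, with $\underline u\le U\le\bar u$. Constants may depend on the flow. For $\e=0$, the symbols $L/\rho_0$ and $D/\rho_0$ denote the forces computed from $P$.

\subsection{Decay at infinity}\label{s41}
The momentum equations say that the forms $u\,d\psi+P\,dx_2$ and $v\,d\psi-P\,dx_1$ are closed. Since $d\psi=0$ along $\Gamma$,
\begin{equation}\label{forces}
\frac D{\rho_0}=-\oint(u\,d\psi+P\,dx_2),\qquad\frac L{\rho_0}=\oint(P\,dx_1-v\,d\psi)
\end{equation}
on any large counterclockwise curve around the airfoils.

We pass to the von Mises coordinates $z=(x_1,y)$, $y=Y(x)$. Let $\delta_0>0$ be small. Since $\nabla w\to0$, there are $r_0$ and $C_1$ such that $|\nabla w|\le\delta_0$ and $|w|\le\delta_0|x|+C_1$ for $|x|\ge r_0$. Take $R_1\ge\max\{r_0,C_1/\delta_0\}$, and let $\chi$ be a fixed smooth function with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $\tilde w=\chi(|x|/R_1)w$ satisfies $|\nabla\tilde w|\le C\delta_0$. The map $x\mapsto z=(x_1,x_2+\tilde w)$ is a bi-Lipschitz diffeomorphism of $\R^2$, with $|x|/2\le|z|\le3|x|/2$. We write its inverse as $x_2=y+k(z)$. For $|z|\ge r_*:=3R_1$ we have $y=Y$, $k=-w$, and
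\[
\p_1k=\tan\theta,\qquad1+\p_yk=\frac{U(y)}{\vr q\cos\theta}.
\]
By \eqref{forces}, the field $\A=(Uv,P)$ satisfies
\begin{equation}\label{divA}
\Div_z\A=0,\qquad\oint_{|z|=r}\A\cdot\frac z{|z|}\,ds=-\frac L{\rho_0}\qquad(r>r_*).
\end{equation}
For fixed $U$, the Bernoulli law gives $d(\vr q)/dP=-(1-M^2)/q$. Hence, with $\Phi=P+i\theta$,
\begin{equation}\label{lin}
\nabla k=\Big(\theta,\ \frac{1-\e U^2}{U^2}\,P\Big)+O(|\Phi|^2),\qquad\A=(U^2\theta,\ P)+O(|\Phi|^2).
\end{equation}
By the implicit function theorem, $\A$ is a smooth function of $(\e,U(y),\nabla k)$ for small $\nabla k$. It vanishes at $\nabla k=0$, and its derivative there is $\operatorname{diag}\big(U^2,U^2/(1-\e U^2)\big)$. We fix $\delta_0$, depending only on $\gamma,m,\underline u,\bar u$, so small that this derivative is uniformly positive definite for $|\nabla k|\le C\delta_0$, and that $|\nabla k|$ is comparable to $|\Phi|$ for $|z|\ge r_*$.

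The map $\Phi$ is quasiregular in $\{|z|>r_*\}$. We use three standard facts on such maps \cite{AIM}. A bounded quasiregular map extends H\"older continuously to an isolated singular point. A locally bounded family with a common distortion bound is locally equicontinuous. The supremum over a disc is bounded by a multiple of the $L^2$ mean over the doubled disc. The first fact, applied to $\Phi(1/z)$, gives
\begin{equation}\label{hoelder}
|\Phi(z)|\le C|z|^{-\delta}\quad\text{for some }\delta\in(0,1).
\end{equation}
To improve this rate we need a Liouville theorem for layered media.

\begin{lemma}\label{l41}
Let $a(y)$ and $b(y)$ be measurable and lie between two positive constants. Let $k$ be a locally Lipschitz solution of $\p_1(a\p_1k)+\p_y(b\p_yk)=0$ in $\R^2\setminus\{0\}$, with zero flux around the origin. If $|\nabla k|\le C/|z|$ for $|z|\le1$ and $\nabla k\to0$ at infinity, then $k$ is constant.
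\end{lemma}

\begin{proof}
As the flux is zero, the weak formulation holds for all compactly supported Lipschitz test functions which are constant near the origin. Let $\bar k_r$ be the mean of $k$ over $B_{2r}\setminus B_r$, and let $\zeta$ be a cut-off function equal to $1$ on $B_1$. Test with $\zeta^2\big(\chi(|z|/r)(k-\bar k_r)+\bar k_r\big)$. Since $|k-\bar k_r|\le C$ on $B_{2r}\setminus B_r$, we obtain $\int_{B_1\setminus B_{2r}}|\nabla k|^2\le C$ for all small $r$. A point has zero capacity, so $k$ is an $H^1_{loc}$ solution in the whole plane. For every $t$, the function $k(x_1+t,y)-k(x_1,y)$ is then a solution which tends to zero at infinity. It vanishes by the maximum principle. So $k=k(y)$, and letting $x_1\to\infty$ gives $k'=0$.
\end{proof}

\begin{lemma}\label{l42}
We have $|\Phi|+|\nabla k|\le C/|z|$ for $|z|\ge r_*$.
\end{lemma}

\begin{proof}
Suppose that $\mu(r)=r\max_{|z|=r}|\Phi|$ is unbounded, and put $\sigma=1-\delta/2$. By \eqref{hoelder}, the function $\mu(r)/(1+r^\sigma/n)$ attains its maximum over $[r_*,\infty)$ at some $r_n$. These maxima tend to infinity with $n$. Hence $\mu_n=\mu(r_n)\to\infty$, $r_n\to\infty$, and $\mu(r)\le\mu_n\max\{1,(r/r_n)^\sigma\}$. Define
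\begin{equation}\label{rescale}
k_n(z)=\frac{k(r_nz)-k(r_ne_1)}{\mu_n},\qquad\Phi_n(z)=\frac{r_n\Phi(r_nz)}{\mu_n},\qquad\A_n(z)=\frac{r_n\A(r_nz)}{\mu_n}.
\end{equation}
Then $|\Phi_n|\le\max\{1,|z|^\sigma\}/|z|$ and $\max_{|z|=1}|\Phi_n|=1$. Along a subsequence, $\Phi_n\to P_\infty+i\theta_\infty\not\equiv0$ and $k_n\to k_\infty$ locally uniformly in $\R^2\setminus\{0\}$. We may also assume that, weakly-$*$ in $L^\infty(\R)$,
\[
U(r_ny)^2\rightharpoonup a(y),\qquad\frac{1-\e U(r_ny)^2}{U(r_ny)^2}\rightharpoonup\frac1{b(y)} .
\]
After rescaling, the error terms in \eqref{lin} are $O(|\Phi_n||\Phi(r_n\cdot)|)$, and they tend to zero locally uniformly. Therefore
\[
\nabla k_\infty=(\theta_\infty,P_\infty/b),\qquad\A_n\rightharpoonup(a\theta_\infty,P_\infty)=(a\p_1k_\infty,\ b\p_yk_\infty).
\]
By \eqref{divA}, $\A_n$ is divergence free and has flux $-L/(\rho_0\mu_n)\to0$. Lemma \ref{l41} shows that $k_\infty$ is constant, so $P_\infty=\theta_\infty=0$. This is a contradiction.
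\end{proof}

\subsection{Lift and displacement}\label{s42}
The following lemma will be used again for the uniqueness.

\begin{lemma}\label{l43}
Let $d\in C^1(\{|z|\ge r_*\})$ satisfy $|\nabla d|\le C/|z|$. Let $\mathbf V$ be a continuous divergence free field with outward flux $\mathcal F$, such that $|\mathbf V|\le C|\nabla d|$ and $\mathbf V\cdot\nabla d\ge c|\nabla d|^2$.
\begin{enumerate}
\item If $\mathcal F\ne0$, then $d/(\mathcal F\log|z|)$ lies between two positive constants for large $|z|$.
\item If $\mathcal F=0$, then $\int_{|z|>r}|\nabla d|^2\le Cr^{-\delta'}$ for some $\delta'>0$, and the oscillation of $d$ on $|z|=r_n$ tends to zero for some sequence $r_n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar d(r)$ be the mean of $d$ on $|z|=r$. On this circle $|d-\bar d(r)|\le C$. The divergence theorem gives
\[
\int_{r_*<|z|<r}\mathbf V\cdot\nabla d\,dz=\mathcal F\,\bar d(r)+O(1).
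\]
Since $\mathcal F^2\le Cr\oint_{|z|=r}|\nabla d|^2$, the left-hand side is at least $c\mathcal F^2\log(r/r_*)$. Together with $|d|\le C\log|z|$, this proves (1).

If $\mathcal F=0$, then $I(r)=\int_{|z|>r}|\nabla d|^2$ is finite. So $r_n\oint_{|z|=r_n}|\nabla d|^2\to0$ along a sequence, and the oscillation tends to zero on these circles. Apply the divergence theorem between $|z|=r$ and $|z|=r_n$, and let $n\to\infty$. With Wirtinger's inequality we get
\[
I(r)\le C\oint_{|z|=r}|d-\bar d(r)|\,|\nabla d|\le-CrI'(r),
\]
which implies the decay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Part (1) follows from Lemma \ref{l42}. By \eqref{P} and part (1),
\[
P=-U(u-U)+O(|x|^{-2}),\qquad d\psi=U\,(dx_2+dw),\qquad|\nabla w|=O(|x|^{-1}),
\]
where $U=U(Y)$. Insert this into \eqref{forces} on $|x|=r$, and note that $U\,d\psi$ is exact. Letting $r\to\infty$ gives $D=0$ and \eqref{KJ}.

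Now apply Lemma \ref{l43} with $d=k=-w$, $\mathbf V=\A$ and $\mathcal F=-L/\rho_0$. This gives the assertion for $L\neq0$. If $L=0$, the local bound for quasiregular maps and Lemma \ref{l43}(2) give $|\nabla k|\le C|\Phi|\le C|z|^{-1-\delta'/2}$. So $k$ has a finite limit.

Finally let $U\to U_\pm$. For any sequence $r_n\to\infty$, use \eqref{rescale} with $\mu_n=1$. As in Lemma \ref{l42}, a subsequence of $k_n$ converges to a solution $k_\infty$ with $|\nabla k_\infty|\le C/|z|$ and flux $-L/\rho_0$. The coefficients are now $a=U_\pm^2$ and $b=U_\pm^2/(1-M_\pm^2)$ for $\pm y>0$. The function
\[
k_*=\tfrac\kappa2\log\big(x_1^2+(1-M_\pm^2)y^2\big),\qquad\pm y\ge0,
\]
solves the same equation. Its flux is $\pi\kappa\sum_\pm U_\pm^2/\sqrt{1-M_\pm^2}$. Choose $\kappa$ so that this equals $-L/\rho_0$. By Lemma \ref{l41}, $k_\infty=k_*$. Hence $k(2re_1)-k(re_1)\to\kappa\log2$ as $r\to\infty$. Since $k$ has bounded oscillation on dyadic annuli, $k/\log|z|\to\kappa$. This is \eqref{loglaw}.
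\end{proof}

\begin{corollary}\label{c44}
Every solution in $\Om$ with $\M\le m$ is admissible. In particular, Propositions \ref{p32} and \ref{p34} hold for all elements of $\mathcal S^m$.
\end{corollary}

\begin{proof}
We have shown that $w$ has a limit $w_\infty\in[-\infty,\infty]$ at infinity. By the maximum principle for \eqref{eqw}, the minimum of $w$ is attained on $\Gamma$ if $w_\infty\ge\min_\Gamma w$. Otherwise its maximum is attained on $\Gamma$.
\end{proof}

\subsection{Flows with a pointwise upstream limit}
\begin{proof}[Proof of Theorem \ref{th3}]
Outside a disc, \eqref{P} holds with $U^2$ replaced by $2(B-h(\rho_0))$, and $\vr$, $1/\vr$, $q$ and $P$ are bounded. So \eqref{Pstar} holds there for suitable $\underline u$ and $P_*$. By \eqref{old}, $(P,\theta)\to(0,0)$ along the negative $x_1$-axis. After enlarging $R_0$, we can apply Lemma \ref{l33} with $R=\infty$. It shows that $(P,\theta)\to(0,0)$ uniformly as $|x|\to\infty$.

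Choose $R'$ such that $u\ge c>0$ and $|v|\le u/10$ for $|x|\ge R'$. On each vertical line with $|x_1|\ge R'$, the function $\psi$ increases from $-\infty$ to $\infty$. As $B$ is constant along streamlines, there are continuous functions $\mathcal B_\pm$ with $B=\mathcal B_\pm(\psi)$ for $\pm x_1\ge R'$. Let $t$ be a regular value of $\psi$ which is not taken on $\Gamma$. Outside a bounded set, $\{\psi=t\}$ consists of one curve going to the left and one going to the right. A non-compact component of this level set has two ends, so both curves belong to the same streamline. Thus $\mathcal B_+(t)=\mathcal B_-(t)$. By Sard's theorem and continuity, $\mathcal B_+=\mathcal B_-=:\mathcal B$. Every point with $|x|\ge2R'$ lies on a streamline which reaches $\{|x_1|\ge R'\}$, so $B=\mathcal B(\psi)$ there.

Define $U$ and $Y$ by $\frac12U(Y)^2+h(\rho_0)=\mathcal B(\psi)$ and $d\psi=U(Y)\,dY$, with $Y=0$ for $\psi=0$. Then the assumptions made at the beginning of this section hold, and so do the conclusions of Theorem \ref{th2}. In particular $D=0$.

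Suppose that $L>0$. For fixed $x_2$, the function $Y(x_1,x_2)$ tends continuously to $+\infty$ as $x_1\to-\infty$. By \eqref{far} and \eqref{old}, $U(Y(x_1,x_2))\to u_0(x_2)$. Hence $\lim_{y\to+\infty}U(y)$ exists and equals $u_0(x_2)$, for every $x_2$. So $u_0$ is constant, contrary to the hypothesis. The case $L<0$ is the same.
\end{proof}

\section{The uniqueness of Kutta flows}\label{s5}

The first lemma controls the difference of two flows at infinity, from one side. It does not use \eqref{weak}, and the two flows may have different lifts.

\begin{lemma}\label{l51}
There is a uniform constant $R_2>R_0$ with the following property. If $(\e,Y^1)$ and $(\e,Y^2)$ belong to $\mathcal S^m$, then one of the two functions $\pm(Y^1-Y^2)$ is bounded below in $\Om$ by $-4\max_{\Ob\cap\overline{B_{R_2}}}|Y^1-Y^2|$.
\end{lemma}

\begin{proof}
By Corollary \ref{c44}, the numbers $r_0$, $C_1$, $R_1$ of Subsection \ref{s41} can be chosen uniformly. Let $k^i$ and $\A^i$ belong to $Y^i$, and put $d=k^1-k^2$. For $|z|\ge r_*$, the fields $\A^1$ and $\A^2$ are given by the same function of $(y,\nabla k)$. Hence $\A^1-\A^2=\mathbf B\nabla d$ with a bounded uniformly positive definite matrix $\mathbf B$, and $\Div(\mathbf B\nabla d)=0$.

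By Lemmas \ref{l42} and \ref{l43}, either $d$ tends to $+\infty$ or $-\infty$, or its oscillation tends to zero on a sequence of large circles. In the last case we may assume that the means of $d$ on these circles all have the same sign or vanish. In every case, the maximum principle shows that one of the functions $\pm d$ is at least $-\max_{|z|=r_*}|d|$ in $\{|z|\ge r_*\}$.

For $|x|\ge2R_1$ we have $x_2=Y^i+k^i(x_1,Y^i)$, $i=1,2$. Subtracting these relations and using the smallness of $\nabla k^2$, we find
\[
(Y^2-Y^1)(x)=\kappa(x)\,d\big(x_1,Y^1(x)\big),\qquad\tfrac12\le\kappa\le2 .
\]
The circle $|z|=r_*$ corresponds to points with $2R_1\le|x|\le6R_1$, and $|x|\ge6R_1$ implies $|z|\ge r_*$. So the lemma holds with $R_2=6R_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Suppose that the theorem is false. Then there are profiles $U_n$ satisfying \eqref{H} and \eqref{weak} with $\delta=1/n$, and distinct solutions $(\e_n,Y_n^1)$ and $(\e_n,Y_n^2)$ with $\M\le m$. Put
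\[
N_n=\|Y_n^1-Y_n^2\|_{C^1(\Ob\cap\overline{B_{R_2}})} .
\]
We first note that $N_n>0$. Otherwise the function $d$ of Lemma \ref{l51} would vanish on $|z|=r_*$ and have one sign outside. It would also vanish at interior points of $\{|z|>r_*\}$, for instance at the image of $x=6R_1e_1$. By the strong maximum principle $d=0$, so $Y_n^1=Y_n^2$. Hence we may define $\vp_n=(Y_n^1-Y_n^2)/N_n$. After exchanging the two solutions if necessary, $\vp_n\ge-4$ in $\Om$.

By Corollary \ref{c44} and Lemma \ref{A1}, we may assume that $U_n$ tends to a constant in $C^2_{loc}$, that $\e_nU_n(0)^2\to s\le m^2$, and that $Y_n^i\to Y^i$ in $C^1_{loc}(\Ob)$. The gradients $\nabla Y^i$ are bounded and locally H\"older continuous on $\Ob$, with values in the convex set $\{\xi:M(s,\xi)\le m\}$. Therefore, on any compact subset of $\Ob$ and for large $n$, the states between $(Y_n^1,\nabla Y_n^1)$ and $(Y_n^2,\nabla Y_n^2)$ are uniformly subsonic. Subtracting the equations \eqref{nondiv}, we obtain on such a set
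\begin{equation}\label{diff}
a^{(n)}_{ij}\p_{ij}\vp_n+b_n\cdot\nabla\vp_n+c_n\vp_n=0,\qquad|b_n|+|c_n|\le C\big(1+|\nabla^2Y_n^2|\big).
\end{equation}
Here $a^{(n)}_{ij}$ belongs to $Y_n^1$.

Away from $\Gamma$, the Hessians $\nabla^2Y_n^2$ are locally bounded by the Schauder estimates. Harnack's inequality for $\vp_n+4$ \cite[Theorems 9.20 and 9.22]{GT} and the interior estimates show that $\vp_n$ is bounded in $C^1$ on compact subsets of $\Om$. Near $\Gamma$ it is bounded in $C^1$ by the normalization. By Lemma \ref{A1}(b), $\|\nabla^2Y_n^2\|_{L^2(B_r(x)\cap\Om)}\le Cr^\beta$ locally. So the same lemma applies to \eqref{diff} with $\sigma=\beta$. A subsequence of $\vp_n$ thus converges in $C^1_{loc}(\Ob)$ to a function $\vp\ge-4$. This function is constant on each $\Gamma_j$, vanishes on $\Gamma_1$, and has norm $1$ in $C^1(\Ob\cap\overline{B_{R_2}})$.

To find its equation, write \eqref{eqY} as
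\[
\Div\Big(\frac{\nabla Y}\vr\Big)=\frac{U'(Y)}{U(Y)}\Big(\vr-\frac{|\nabla Y|^2}\vr\Big).
\]
Subtract the equations for $Y_n^1$ and $Y_n^2$ and divide by $N_n$. All terms which contain $U_n'$ or $U_n''$ tend to zero locally uniformly. In the limit,
\[
\Div(\mathbf G\nabla\vp)=0,\qquad\mathbf G=\int_0^1\nabla_\xi\Big(\frac\xi{\vr(s,\xi)}\Big)\Big|_{\xi=t\nabla Y^1+(1-t)\nabla Y^2}\,dt .
\]
The integrand is symmetric, with eigenvalues $1/\vr$ and $1/(\vr(1-M^2))$. So $\mathbf G$ is uniformly elliptic in $\Om$, and it is locally H\"older continuous on $\Ob$.

Let $l<\min_\Gamma\vp$. The function $g=(l-\vp)_+$ is bounded and vanishes near $\Gamma$. Testing with $\zeta_n^2g$ and letting $n\to\infty$ gives $g=0$. Hence $\vp$ attains its minimum on $\Gamma$. By Lemma \ref{A2}, $\vp$ is constant, so $\vp=0$. This contradicts the normalization.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
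Existence and uniqueness in (1) follow from Theorems \ref{th1}(1) and \ref{th4}. Suppose that there are such flows with $\delta\to0$ and $L=0$. By Corollary \ref{c44} and Lemma \ref{A1}, a subsequence of their labels converges in $C^1_{loc}(\Ob)$. The limit $Y$ is harmonic, vanishes on $\Gamma$, and satisfies $\nabla Y\to e_2$. So it is the stream function of the classical Kutta flow. By \eqref{P}, $L/\rho_0=\oint_\Gamma P\,dx_1$ converges to a positive multiple of the lift of that flow, which is not zero. This contradiction proves (1).

For (2), the proof of Theorem \ref{th3} shows that such a flow satisfies \eqref{bern} and \eqref{far} for some profile $U$, and that $L=0$. Then $Y-x_2$ tends to a constant $w_\infty$, so $U(x_2+w_\infty)=u_0(x_2)$. Thus $U$ satisfies \eqref{H} and \eqref{weak}, which contradicts (1).
\end{proof}

\section{The critical density and the continuation to the sonic state}\label{s6}

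We now complete the proof of Theorem \ref{th1}. By Corollary \ref{c44} and Lemma \ref{A1}, every sequence in $\mathcal S^m$ has a subsequence which converges in $\R\times C^1_{loc}(\Ob)$. By Proposition \ref{p34}, the gradients then converge uniformly in $\Om$, and the values of $\M$ converge. So $\mathcal S^m$ is compact for the distance $|\e-\tilde\e|+\sup|\nabla Y-\nabla\tilde Y|$. This distance induces the topology of $\R\times C^1_{loc}(\Ob)$ on $\mathcal S^m$, and $\M$ is continuous there.

Let $Z_m$ be the set of solutions with $\e=0$ which lie on a continuum in $\mathcal S^m$ that meets $\{\M=m\}$. By Proposition \ref{p36}, $Z_m$ is not empty. It is compact, because the continua in $\mathcal S^m$ form a compact set.

We claim that $Z_{m'}\subset Z_m$ for $m<m'$. Let $\mathcal K$ be a continuum which joins a point of $Z_{m'}$ to $\{\M=m'\}$. By the boundary bumping theorem \cite{Nadler}, every component of a proper closed subset of a continuum meets the boundary of that subset. So the component of $\mathcal K\cap\{\M\le m\}$ through the given point meets $\{\M=m\}$. This proves the claim.

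Hence there is a point in $\bigcap_{m<1}Z_m$. For each $m$, choose a continuum in $\mathcal S^m$ which joins this point to $\{\M=m\}$, and let $\C$ be the union of these continua. Then $\C$ is connected, and $\M$ takes every value of $[0,1)$ on it. The values of $\e$ on $\C$ form an interval which contains $0$. Its right endpoint $\e_{cr}$ is positive, since $\M=0$ for $\e=0$, and it is at most $(\sup U)^{-2}$. Put
\[
\rho_{cr}=(\gamma\e_{cr})^{-1/(\gamma-1)} .
\]
By Proposition \ref{p21}, $\C$ contains a Kutta flow with data $(\rho_0,U)$ for every $\rho_0>\rho_{cr}$. Theorem \ref{th1} is proved. \qed

\appendix
\section{Linear equations with the Kutta--Joukowski condition}\label{app}

Throughout the appendix, $(a_{ij})$ is a measurable symmetric matrix with eigenvalues in $[1-m^2,1]$. H\"older norms refer to the inner metric of the domain, which matters only at a cusp. Bounded parts of $\Om_R$ are contained in finite unions of Lipschitz subdomains, so the embeddings of Sobolev and Rellich hold.

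\begin{lemma}\label{A1}
Let $G'\Subset G$ be bounded relatively open subsets of $\Ob_R$, $R\le\infty$. Let $\vp\in H^2(G)$ be constant on each boundary component of $\Om_R$, and let $a_{ij}\p_{ij}\vp=f$.
\begin{enumerate}
\item[(a)] $\|\nabla^2\vp\|_{L^2(G')}\le C\big(\|f\|_{L^2(G)}+\|\nabla\vp\|_{L^2(G)}\big)$.
\item[(b)] Let $\sigma\in(0,1]$, and suppose that $\|f\|_{L^2(B_r(x)\cap G)}\le Fr^\sigma$ for all $x$ and all $r\le1$. Then for some $\beta\in(0,1)$, depending only on $m$, $\sigma$ and the airfoils,
\[
\sup_{x,\ r\le1}r^{-\beta}\|\nabla^2\vp\|_{L^2(B_r(x)\cap G')}+\|\nabla\vp\|_{C^\beta(G')}\le C\big(F+\|\nabla\vp\|_{L^2(G)}\big).
\]
\item[(c)] If $\vp$ is only known to be in $H^2$ away from the trailing edges, but $\nabla\vp$ is bounded and $f\in L^2(G)$, then $\vp\in H^2(G')$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a given point, rotate the axes so that $(a_{ij})=\operatorname{diag}(a_1,a_2)$. Multiplying the equation by $\p_{11}\vp/a_2+\p_{22}\vp/a_1$ gives Bernstein's inequality
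\begin{equation}\label{bernstein}
|\nabla^2\vp|^2\le-\frac4{1-m^2}\det\nabla^2\vp+Cf^2 .
\end{equation}

Fix $x_0\in\overline{G'}$. We define a field $V$ near $x_0$ and a linear subspace $\Xi\subset\R^2$. If $x_0$ is an interior point, let $V=\nabla\vp$ and $\Xi=\R^2$. If $x_0$ is on the boundary, we use that $\nabla\vp$ is normal to the boundary. Choose a Lipschitz field of rotations $\mathsf R(x)$ which turns the normal at each boundary point into the normal at $x_0$ of the same side, and put $V=\mathsf R\nabla\vp$. At a trailing edge there are two sides. The angle of rotation on each is Lipschitz and vanishes at $x_0$, so it has an extension which is Lipschitz in the inner metric. On each side, $V$ takes its values in a fixed line through the origin. Let $\Xi$ be this line at a smooth boundary point, and the intersection of the two lines at a trailing edge. In all cases, \eqref{bernstein} implies
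\begin{equation}\label{bernV}
|\nabla V|^2\le-K\det\nabla V+C(f^2+|V|^2),\qquad K>0 .
\end{equation}

Let $\xi\in\Xi$, let $\zeta$ be a cut-off function supported near $x_0$, and put $W=\zeta(V-\xi)$. We claim that $\int\det\nabla W\,dx=0$. On each side $W$ takes its values in a fixed line through the origin. After a linear change of the target, either $W_1$ vanishes on the whole boundary, or $W_1$ vanishes on one side and $W_2$ on the other. For smooth $W$ the integral equals $\oint W_1\,dW_2=0$. The general case follows by approximation in $H^1$: truncate the components, cut off logarithmically at the trailing edge, and then smooth them, keeping the zero traces. Multiplying \eqref{bernV} by $\zeta^2$, we now obtain
\begin{equation}\label{caccV}
\int\zeta^2|\nabla V|^2\le C\int|\nabla\zeta|^2|V-\xi|^2+C\int\zeta^2(f^2+|V|^2).
\end{equation}
With $\xi=0$ and a covering argument this gives (a). For (c), let $\zeta$ vanish in shrinking neighbourhoods of the trailing edge, with $\|\nabla\zeta\|_{L^2}$ bounded.

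For (b), let $S_r$ be the component of $B_r(x_0)\cap\Om_R$ adjacent to $x_0$. We consider those $r$ for which $S_{2r}$ is a disc, a curved half disc or a curved sector, according to the type of $x_0$. The sets $S_{2r}\setminus S_r$, rescaled to unit size, are uniformly bi-Lipschitz to an annulus or an annular sector, which is slit in the case of a cusp. By the Poincar\'e and trace inequalities, the mean of $V$ over $S_{2r}\setminus S_r$ lies within $C\|\nabla V\|_{L^2(S_{2r}\setminus S_r)}$ of each of the lines, and hence of $\Xi$. Therefore
\[
\inf_{\xi\in\Xi}\int_{S_{2r}\setminus S_r}|V-\xi|^2\le Cr^2\int_{S_{2r}\setminus S_r}|\nabla V|^2 .
\]
Put $I(r)=\int_{S_r}|\nabla V|^2$. Then \eqref{caccV} yields
\[
I(r)\le C\big(I(2r)-I(r)\big)+C\big(F^2r^{2\sigma}+r\|\nabla\vp\|_{L^4}^2\big),
\]
and the $L^4$ norm is controlled by (a). Adding $CI(r)$ to both sides (Widman's hole filling) and iterating, we see that a bound $I(r)\le C'r^{2\beta}$ propagates from one radius to all smaller ones, for some $\beta>0$.

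For an arbitrary point we use this three times. We center first at the nearest trailing edge, down to the distance from it; then at the nearest boundary point, down to the distance from the boundary; and then at the point itself. This gives the first estimate in (b). The second follows from Morrey's Dirichlet growth theorem on each Lipschitz subdomain.
\end{proof}

\begin{lemma}\label{A2}
Let $\vp\in C^1(\Ob_R)$, $R\le\infty$, be constant on $\Gamma_j$. Suppose that either $\vp\in H^2_{loc}(\Om_R)$ and $a_{ij}\p_{ij}\vp+b\cdot\nabla\vp=0$ with $b$ bounded, or $\Div(\mathbf G\nabla\vp)=0$ with $\mathbf G$ symmetric, uniformly elliptic and locally H\"older continuous on $\Ob_R$. If $\vp$ attains its minimum or its maximum on $\Gamma_j$, then $\vp$ is constant.
\end{lemma}

\begin{proof}
Let $t_+$ and $t_-$ be the unit tangents of the two sides at $T_j$, pointing away from $T_j$. Since $\alpha_j<\pi$, the vector $\nu=-(t_++t_-)/|t_++t_-|$ is defined, and $B_r(T_j+r\nu)\subset\Om_R$ for small $r$. As $\nabla\vp(T_j)\cdot t_\pm=0$, we have $\p_\nu\vp(T_j)=0$.

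The extremum is attained at $T_j$. If $\vp$ is not constant, the strong maximum principle and Hopf's lemma in this disc give $\p_\nu\vp(T_j)\ne0$, a contradiction. For the first equation, Hopf's lemma follows from the usual barrier and \cite[Theorems 9.1 and 9.6]{GT}. For divergence form equations with H\"older continuous coefficients it is \cite[Lemma 7]{FG}; see also \cite{AN}.
\end{proof}

\begin{lemma}\label{A3}
Let $R<\infty$. Let $X$ be the space of all $\vp\in H^2(\Om_R)$ which vanish on $\Gamma_1$, are constant on each $\Gamma_j$, and take one and the same constant value on both walls. If $b$ is bounded, then $\mathcal L=a_{ij}\p_{ij}+b\cdot\nabla$ is an isomorphism from $X$ onto $L^2(\Om_R)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Injectivity.} Let $\mathcal L\vp=0$. Since $b\cdot\nabla\vp\in L^4$, Lemma \ref{A1}(b) gives $\vp\in C^1(\Ob_R)$. If $\vp$ were not constant, then by Lemma \ref{A2} both its maximum and its minimum would be attained on the walls. There $\vp$ has only one value. So $\vp$ is constant, and $\vp=0$.

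\emph{Step 2. Reduction to the Laplacian.} Step 1 applies to all the operators $\mathcal L_t=(1-t)\Delta+t\mathcal L$, $0\le t\le1$. By Lemma \ref{A1}(a), $\|\vp\|_{H^2}\le C(\|\mathcal L_t\vp\|_{L^2}+\|\vp\|_{H^1})$ on $X$. Injectivity and Rellich's theorem remove the last term, uniformly in $t$. By the method of continuity, it suffices to show that $\Delta X$ is dense in $L^2$.

\emph{Step 3. The Laplacian.} Let $f\in C_c^\infty(\Om_R)$. For $\mathbf c\in\R^N$, let $\vp\in C(\Ob_R)$ solve $\Delta\vp=f$, with $\vp=0$ on $\Gamma_1$, and with the entries of $\mathbf c$ as its values on $\Gamma_2,\dots,\Gamma_N$ and on the walls. It is $C^2$ up to the boundary away from the trailing edges.

Near $T_j$ use the conformal variable $Z=(x-T_j)^{1/\mu}$, where $x=x_1+ix_2$ and $\mu=2-\alpha_j/\pi\in(1,2]$. The two sides are mapped to two arcs which form a $C^1$ curve through $Z=0$. If $x(t)$ is a side parametrized by arc length from $T_j$, with curvature $\kappa(t)$, then its image has the curvature
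\[
\mu|Z|^{\mu-1}\Big(\kappa(t)+\Big(\frac1\mu-1\Big)\operatorname{Im}\frac{x'(t)}{x(t)-T_j}\Big).
\]
The bracket is Lipschitz in $t$. So the curvature is H\"older continuous and vanishes at $Z=0$, and the image curve is of class $C^{2,\beta}$ for some $\beta>0$. Since $\vp$ is harmonic near $T_j$, it is $C^2$ up to the boundary as a function of $Z$.

Let $\sigma_j$ be its normal derivative at $Z=0$. If $\sigma_j=0$, then $|\nabla_Z\vp|\le C|Z|$, and so
\[
|\nabla_x\vp|\le C|x-T_j|^{2/\mu-1}\le C .
\]
By Lemma \ref{A1}(c), $\vp$ is then in $H^2$ near $T_j$. The map $\mathbf c\mapsto(\sigma_1,\dots,\sigma_N)$ is affine from $\R^N$ to $\R^N$. An element of the kernel of its linear part gives a harmonic function in $X$, which vanishes by Step 1. So the map is onto, and we can choose $\mathbf c$ with $\sigma_1=\dots=\sigma_N=0$. Then $\vp\in X$ and $\Delta\vp=f$.
\end{proof}

\end{document}
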